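\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,fullpage}
\usepackage{hyperref}
\hypersetup{colorlinks, citecolor=red, linkcolor=blue, urlcolor=blue}

\newcommand{\defterm}[1]{\textbf{#1}}
\newcommand{\csf}[1]{\mathbf{X}_{#1}}
\newcommand{\upol}[1]{\mathbf{U}_{#1}}
\DeclareMathOperator{\type}{type}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Cat}{Cat}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Ee}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\claim}[2]{\medskip\noindent\underline{Claim #1:} \emph{#2}\smallskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}{Question}

\title{Almost every tree is determined by its chromatic symmetric function}
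\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is an open problem of Stanley to decide whether two non-isomorphic trees can share a chromatic symmetric function.
Aliste-Prieto, Martin, Wagner and Zamora showed that this function determines the generalized degree polynomial of a tree.
We show that it almost always determines the whole tree.
First, we recover a branch of the tree from a gap in the sizes of its limbs.
Second, we show that one known branch determines the rest of the tree, under a divisibility condition on these sizes.
Third, we prove that both hypotheses hold for all but a fraction $\exp(-n^{1/500})$ of the trees on $n$ vertices, labeled or unlabeled, when $n$ is large.
\end{abstract}
\maketitle

\section{Introduction}

Stanley's \defterm{chromatic symmetric function} (CSF) $\csf{G}$ is the generating function for the proper colorings of a graph $G$ that records how often each color is used \cite{Stanley}.
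It refines the chromatic polynomial, and on trees it is equivalent to the $U$-polynomial of Noble and Welsh \cite{NW}.

Say that a tree $T$ is \defterm{determined by its CSF} if every tree $T'$ with $\csf{T'}=\csf{T}$ is isomorphic to $T$.
Stanley's question, open since \cite{Stanley}, is whether all trees have this property.
For some other natural invariants the property fails for a typical tree.
Schwenk \cite{Schwenk} proved that any fixed rooted tree is a limb of almost every tree, and deduced that almost no tree is determined by its spectrum.
Likewise, almost no tree is determined by the terms of its CSF that come from spanning forests with a bounded number of edges \cite{Awan}.

The answer to Stanley's question is positive for trees with at most 29 vertices \cite{HJ}, spiders \cite{MMW}, 2-spiders \cite{HC}, caterpillars \cite{APZ,LS}, trees with exactly two vertices of degree at least three \cite{WYZ}, and trees of diameter at most five \cite{APdMOZ,GOT}.
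More recently, Zeng \cite{Zeng} and Awan \cite{Awan} treated proper trees with multiplicity-isolated cores, and Orellana and Tomba \cite{OT} reduced the general problem to proper trees.
Each class on this list omits some fixed limb, so it has density zero by Schwenk's theorem.
To our knowledge, no positive proportion of trees was previously known to be determined by the CSF.

A second line of work extracts invariants from the CSF of an arbitrary tree.
Martin, Morin and Wagner \cite{MMW} obtained the subtree polynomial.
Aliste-Prieto, Martin, Wagner and Zamora \cite[Theorem~6]{APMWZ}, settling a conjecture of Crew \cite{Crew}, obtained the stronger \defterm{generalized degree polynomial} (GDP), which counts vertex sets according to their size and their numbers of internal and boundary edges.
Liu and Tang \cite{LT,Tang} extended that theorem to tuples of vertex sets and derived further local statistics from the GDP.
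The purpose of this paper is to show that, for almost every tree, the GDP in the theorem of \cite{APMWZ} can be replaced by the isomorphism type itself.

There are three steps. The first two are deterministic, and their hypotheses involve only the orders of \defterm{limbs}, the pieces obtained by deleting one edge.

First, suppose that the orders of the limbs of $T$ skip an interval, and that the skip occurs at a single vertex.
Under a mild additional condition, $\csf{T}$ determines the branches responsible for the skip (Theorem~\ref{thm:gap}).
This is proved in Section~\ref{sec:gap} by comparing three families of coefficients.

Second, suppose that two trees with the same CSF have a limb $A$ in common.
We attach to $A$ an ideal $I_A$ of symmetric functions, and show that the rooted polynomials of the two complementary limbs agree modulo $I_A$.
If the orders of the limbs satisfy a divisibility condition, then Eisenstein's criterion applies in the quotient ring, and the two trees are isomorphic (Theorem~\ref{thm:cancel}).
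The limb $A$ may be much smaller than the tree.
This is the subject of Section~\ref{sec:cancel}.

Third, we show in Section~\ref{sec:random} that a random tree satisfies both hypotheses.
The outcome is our main result (Theorem~\ref{thm:main}): \emph{for all large $n$, the proportion of $n$-vertex trees that are not determined by their CSF is at most $\exp(-n^{1/500})$, both for labeled and for unlabeled trees.}

Several ingredients come from earlier work.
Differentiating the CSF with respect to power sums goes back to Stanley \cite{Stanley} and is used in \cite{WYZ,Awan}.
Reconstruction from the sizes of the parts of edge cuts appears in \cite{OS,LS}.
Our rooted polynomial is the rooted $U$-polynomial of Aliste-Prieto, de Mier and Zamora \cite{APdMZ}.
Recovering a rooted tree by unique factorization is an idea found already in \cite{GM}, and Loehr and Warrington \cite{LW} applied Eisenstein's criterion to a different specialization of a rooted CSF.

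We do not settle Stanley's question.
The last section gives two further applications of the method, one of which holds for every tree, and describes what is still missing.

\section{Background}\label{sec:background}

The \defterm{order} $|T|$ of a tree is its number of vertices. Throughout, $T$ is a tree of order $n$, and subtrees are nonempty.
Deleting an edge of $T$ leaves two components.
Each of them, rooted at its endpoint of the deleted edge, is a \defterm{limb} of $T$.
The limb complementary to $A$ is written $T-A$, and $\Sigma(T)$ is the set of orders of limbs of $T$.
The \defterm{branches} at a vertex $v$ are the limbs obtained by deleting $v$.
Every tree has a \defterm{centroid}, that is, a vertex at which all branches have order at most $n/2$.

A \defterm{sublimb} of a rooted tree $B$ consists of a vertex and all its descendants, and is rooted at that vertex.
It is \defterm{proper} if it is not $B$ itself, and $K(B)$ denotes the set of orders of the proper sublimbs.
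The \defterm{branches of $B$} are the branches at its root.
A sublimb of a limb of $T$ is again a limb of $T$.
Isomorphisms of rooted trees preserve roots.

\subsection{The chromatic symmetric function}

Let $\Lambda=\Qq[p_1,p_2,\dots]$ be the ring of symmetric functions, where $p_k$ is the power sum of degree $k$.
For a graph $G=(V,E)$ and $F\subseteq E$, let $\type(F)$ be the partition formed by the orders of the components of $(V,F)$.
By \cite[Theorem~2.5]{Stanley},
\[
\csf{G}=\sum_{\kappa\text{ proper}}\ \prod_{v\in V}x_{\kappa(v)}=\sum_{F\subseteq E}(-1)^{|F|}p_{\type(F)}.
\]
If $G$ is a forest, then $\type(F)$ has $|V|-|F|$ parts. Hence $\csf{G}$ carries the same information as its signless version
\[
\upol{G}=\sum_{F\subseteq E}p_{\type(F)},
\]
which is multiplicative over components and equals $1$ for the empty forest.
Applying $\partial_i=\partial/\partial p_i$ amounts to marking and removing a component of order $i$. Thus
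\begin{equation}\label{eq:derivative}
\partial_{i_1}\cdots\partial_{i_r}\upol{T}=\sum_{(S_1,\dots,S_r)}\upol{T\sm(S_1\cup\dots\cup S_r)},
\end{equation}
summed over ordered tuples of pairwise disjoint subtrees with $|S_j|=i_j$.
In particular, $\partial_k\partial_{n-k}\upol{T}$ is the number of limbs of order $k$.

\subsection{Rooted polynomials}

For a rooted tree $B$, define elements of $\Lambda[y]$ by
\[
f_B=\sum_{S}y^{|S|}\,\upol{B\sm S},\qquad g_B=f_B+\upol{B},
\]
where $S$ runs over the subtrees containing the root.
Both are monic of degree $|B|$ in $y$, and homogeneous if $y$ is given degree $1$.
Their constant terms are $0$ and $\upol{B}$ respectively.
The components of $B\sm S$ form an arbitrary family of pairwise disjoint proper sublimbs.
If $B_1,\dots,B_r$ are the branches of $B$, then
\begin{equation}\label{eq:recursion}
f_B=y\,g_{B_1}\cdots g_{B_r}.
\end{equation}

Let $\varphi\colon\Lambda[y]\to\Lambda$ be the $\Lambda$-linear map with $\varphi(y^k)=p_k$ for $k\geq1$ and $\varphi(1)=-1$.
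Grouping edge sets by the component of the root gives
\begin{equation}\label{eq:phi}
\varphi(f_B)=\upol{B},\qquad \varphi(g_B)=0.
\end{equation}
If $A$ is a limb of $T$, then rooting $T$ at the root of $T-A$ gives
\begin{equation}\label{eq:edge}
\upol{T}=\varphi(g_A\,f_{T-A}).
\end{equation}

\begin{example}
A single vertex has $f=y$ and $g=y+p_1$.
The path on three vertices has $f=y(y+p_1)^2$ when rooted at its center, and $f=y(y^2+p_1y+p_2+p_1^2)$ when rooted at an end.
In both cases $\varphi(f)=p_3+2p_1p_2+p_1^3$.
\end{example}

\begin{lemma}[{\cite[Theorem~9]{APdMZ}}]\label{lem:rooted}
If $f_B=f_{B'}$, then the rooted trees $B$ and $B'$ are isomorphic.
\end{lemma}

\begin{proof}
Each $g_C$ is irreducible, being the sum of $p_{|C|}$ and a polynomial not involving $p_{|C|}$.
By \eqref{eq:recursion} and unique factorization, $f_B$ determines the multiset of the $g_{B_i}$, and hence of the $f_{B_i}$. Now use induction.
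\end{proof}

\section{The chromatic symmetric function determines the branches in a gap}\label{sec:gap}

Our first task is to find a limb that $T$ shares with every tree having the same CSF.

Let $P$ and $Q$ be distinct branches at a vertex $v$ of $T$, and let $C$ be the tree obtained by deleting both, rooted at $v$.
Put $k=|P|$, $d=|C|$ and $l=|Q|$, so that $k+d+l=n$.
We call $(P,C,Q)$ a \defterm{gap} of $T$ if
\begin{enumerate}[label=(G\arabic*)]
\item $P$ and $T-Q$ are the only limbs of $T$ with order in $[k,k+d]$; and
\item $d\leq n/2$, and no limb of $T$ has order $d$.
\end{enumerate}
Passing to complementary limbs shows that $(Q,C,P)$ is then a gap as well.

\begin{theorem}\label{thm:gap}
Let $(P,C,Q)$ be a gap of $T$, and let $T'$ be a tree with $\csf{T'}=\csf{T}$.
Then $T'$ has a gap $(P',C',Q')$ with $C'\cong C$.
In particular, every branch of $C$ is isomorphic to a limb of $T'$.
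\end{theorem}

\begin{proof}
By Lemma~\ref{lem:rooted}, it is enough to prove the following two claims.

\claim{1}{$T'$ has a gap whose three parts have orders $k,d,l$.}

By \eqref{eq:derivative}, the trees $T$ and $T'$ have equally many limbs of each order.
Since $\partial_k\partial_d\partial_l\upol{T'}=\partial_k\partial_d\partial_l\upol{T}>0$, the vertices of $T'$ can be partitioned into subtrees $P',C',Q'$ of orders $k,d,l$.
Contracting these subtrees gives a path on three vertices, whose two ends are limbs.
By (G2), the middle one is $C'$.
Each edge of the path from $P'$ to $Q'$ has, on the side of $P'$, a limb with order in $[k,k+d]$.
There are only two such limbs, so this path has exactly two edges.
Thus $P'$ and $Q'$ are branches at a common vertex of $C'$, and $(P',C',Q')$ is a gap.

\claim{2}{For any gap, $f_C$ can be computed from $\upol{T}$, $k$ and $d$.}

Root $T$ at $v$. We assert that for $0\leq j<d$,
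\begin{equation}\label{eq:three}
[y^{n-k-j}]f_{T-P}=\partial_k\partial_{n-k-j}\upol{T},\qquad
[y^{n-l-j}]f_{T-Q}=\partial_l\partial_{n-l-j}\upol{T},\qquad
[y^{n-j}]f_{T}=\partial_{n-j}\upol{T}.
\end{equation}
Let $S_1,S_2$ be disjoint subtrees of orders $k$ and $n-k-j$.
Each edge of the path between them has, on the side of $S_1$, a limb with order in $[k,k+j]$.
By (G1) that limb is $P$.
So $S_1=P$, the path is the single edge from $P$ to $v$, and $S_2$ contains $v$.
Conversely, every subtree of $T-P$ of order $n-k-j$ containing $v$ can serve as $S_2$.
The first identity now follows from \eqref{eq:derivative}, and the second follows by symmetry.
For the third, each branch at $v$ has order at most $\max(k,l,d-1)\leq n-d$, so each subtree of order $n-j$ contains $v$.

By \eqref{eq:recursion} we have $f_{T-P}=f_Cg_Q$, $f_{T-Q}=f_Cg_P$ and $f_T=f_Cg_Pg_Q$. Therefore
\[
f_C\,f_T=f_{T-P}\,f_{T-Q}.
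\]
All four polynomials are monic, and \eqref{eq:three} gives the top $d$ coefficients of three of them.
These determine the top $d$ coefficients of $f_C$.
Since $f_C$ has degree $d$ and constant term $0$, they determine $f_C$.
\end{proof}

\begin{example}
As in \cite{APMWZ}, let $\Cat(a_1,\dots,a_r)$ be the caterpillar whose $i$th spine vertex carries $a_i-1$ leaves.
For $T=\Cat(3,2,6)$ we have $\Sigma(T)=\{1,3,5,6,8,10\}$, and the middle spine vertex gives a gap with $(k,d,l)=(3,2,6)$.
For $j=1$, the three quantities in \eqref{eq:three} are $6p_1$, $3p_1$ and $8p_1$.
Hence $f_C=y^2+(6+3-8)p_1y=y(y+p_1)$, as expected.
\end{example}

\section{A nonresonant limb determines the rest of the tree}\label{sec:cancel}

We next show how to cancel the factor $g_A$ in \eqref{eq:edge}.
For a rooted tree $A$ of order $a$, let $I_A\subseteq\Lambda$ be the homogeneous ideal generated by
\[
q_j=\varphi(y^jg_A),\qquad j\geq1.
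\]
Each $q_j$ is the sum of $p_{a+j}$ and a polynomial in $p_1,\dots,p_{a+j-1}$.
By triangularity, as for the chromatic bases of \cite{CvW}, the elements $p_1,\dots,p_a,q_1,q_2,\dots$ are algebraically independent and generate $\Lambda$.
In particular, we may identify $\Lambda/I_A$ with $\Qq[p_1,\dots,p_a]$.
Congruences between elements of $\Lambda[y]$ are understood coefficientwise, and are preserved by $\varphi$.

\begin{proposition}\label{prop:congruence}
Let $T$ and $T'$ be trees with the same CSF, each having a limb isomorphic to $A$, and let $B$ and $B'$ be the complementary limbs.
Then $f_B\equiv f_{B'}\pmod{I_A}$.
\end{proposition}

\begin{proof}
Write $f_B-f_{B'}=\sum_{j\geq1}c_jy^j$.
By \eqref{eq:edge}, $\sum_jc_jq_j=\upol{T}-\upol{T'}=0$.
Regard this as an identity in the variables $p_1,\dots,p_a,q_1,q_2,\dots$ and differentiate with respect to $q_i$.
We get $c_i=-\sum_jq_j\,\partial c_j/\partial q_i\in I_A$.
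\end{proof}

\begin{example}\label{ex:leaf}
Let $A$ be a single vertex.
By \eqref{eq:edge}, $\upol{C}\in I_A$ for every tree $C$ of order at least $2$.
Hence $f_B\equiv y^{|B|-\ell}(y+p_1)^{\ell}$, where $\ell$ is the number of non-root leaves of $B$.
In this case the congruence only counts leaves.
\end{example}

To do better we need the factors in \eqref{eq:recursion} to stay irreducible modulo $I_A$.
We will test this in smaller quotients, one for each sublimb of $A$.

\begin{lemma}\label{lem:nested}
If $R$ is a sublimb of $A$, then $I_A\subseteq I_R$.
\end{lemma}

\begin{proof}
By induction we may assume that $R$ is a branch of $A$.
Then $yg_R$ divides $f_A$, so $\varphi(y^jf_A)\in I_R$ for all $j\geq0$.
For $j\geq1$ it follows that $\varphi(y^jg_A)=\varphi(y^jf_A)+p_j\varphi(f_A)\in I_R$.
\end{proof}

\begin{lemma}\label{lem:powersums}
Let $R$ be a rooted tree of order $m\geq2$, and let $J$ be the prime ideal $(p_1,\dots,p_{m-1})$ of the ring $\Lambda/I_R=\Qq[p_1,\dots,p_m]$. In this ring:
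\begin{enumerate}[label=(\alph*)]
\item every homogeneous element whose degree is not divisible by $m$ lies in $J$;
\item $p_s\notin J^2$ for every $s\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds because the quotient by $J$ is $\Qq[p_m]$.

For (b), let $1\leq i\leq m$.
The coefficient of $y^{m-i}$ in $g_R$ is homogeneous of degree $i$ and has nonnegative coefficients as a polynomial in the power sums.
So it is congruent modulo $J^2$ to $\nu_ip_i$ for some $\nu_i\geq0$, and $\nu_m=1$.
The relation $\varphi(y^kg_R)=0$ therefore gives
\[
p_{k+m}\equiv-p_mp_k-\sum_{i=1}^{m-1}\nu_i\,p_i\,p_{k+m-i}\pmod{J^2}\qquad(k\geq1).
\]
By (a), the $i$th summand lies in $J^2$ unless $i\equiv k\pmod m$.
Induction on $t$ now yields first $p_{tm}\equiv-(-p_m)^t$ for $t\geq1$, and then
\[
p_{tm+j}\equiv(1+t\nu_j)(-p_m)^t\,p_j\pmod{J^2}\qquad(t\geq0,\ 0<j<m).
\]
None of these elements lies in $J^2$.
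\end{proof}

Call a limb $A$ of $T$ \defterm{nonresonant} if, for every integer $s$ with $1\leq s\leq n$, there is a sublimb of $A$ whose order divides none of the positive integers of the form
\begin{equation}\label{eq:nonresonant}
k\quad\text{or}\quad s-k,\qquad k\in K(T-A).
\end{equation}
The sublimb is allowed to depend on $s$.

\begin{lemma}\label{lem:eisenstein}
Let $A$ be a nonresonant limb of $T$, and let $B=T-A$.
\begin{enumerate}[label=(\alph*)]
\item If $C$ is a proper sublimb of $B$, then $g_C$ is irreducible in $(\Lambda/I_A)[y]$.
\item If $C_1,\dots,C_r$ are pairwise disjoint proper sublimbs of $B$ and $r\geq2$, then $\varphi(g_{C_1}\cdots g_{C_r})\notin I_A$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (a), let $C_1,\dots,C_r$ be the branches of $C$ and put $H=f_C=y\,g_{C_1}\cdots g_{C_r}$.
In case (b), put $H=g_{C_1}\cdots g_{C_r}$.
In both cases let $s$ be the degree of $H$ in $y$, so that $1\leq s\leq n$ and
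\begin{equation}\label{eq:expand}
H=\sum_{\{D_1,\dots,D_t\}}y^{\,s-|D_1|-\dots-|D_t|}\,\upol{D_1}\cdots\upol{D_t}.
\end{equation}
The sum is over all families of pairwise disjoint sublimbs of $C_1,\dots,C_r$, including the empty family.
Each sublimb $D$ that occurs satisfies $|D|\in K(B)$ and $|D|<s$.

Choose a sublimb $R$ of $A$ whose order $m$ divides none of the positive integers \eqref{eq:nonresonant} for this $s$.
Since $K(B)$ is nonempty, $m\geq2$.
Work in $\Lambda/I_R$, with $J$ as in Lemma~\ref{lem:powersums}.
By part (a) of that lemma, both $\upol{D}$ and $p_{s-|D|}$ lie in $J$ for every $D$ that occurs in \eqref{eq:expand}.
So each term with $t\geq1$ has its coefficient in $J$, and $\varphi$ sends it into $J^2$. That is,
\[
H\equiv y^s\pmod J,\qquad \varphi(H)\equiv p_s\pmod{J^2}.
\]
By Lemma~\ref{lem:powersums}(b), $\varphi(H)\notin J^2$.
In particular $\varphi(H)$ is nonzero modulo $I_R$, which proves (b) by Lemma~\ref{lem:nested}.

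In case (a) we also have $s=|C|\in K(B)$, so $m\nmid s$ and $\upol{C}=\varphi(H)\in J\sm J^2$.
Eisenstein's criterion at $J$ shows that $g_C=H+\upol{C}$ is irreducible over $\Lambda/I_R$.
Since $g_C$ is monic, a proper factorization over $\Lambda/I_A$ could be taken to have monic factors of positive degree.
By Lemma~\ref{lem:nested} it would reduce to a proper factorization over $\Lambda/I_R$, so none exists.
\end{proof}

\begin{theorem}\label{thm:cancel}
Let $A$ be a nonresonant limb of $T$.
If a tree $T'$ has a limb isomorphic to $A$ and $\csf{T'}=\csf{T}$, then $T'\cong T$.
\end{theorem}

\begin{proof}
Let $B=T-A$.
By Proposition~\ref{prop:congruence}, it suffices to prove the following statement: if $C$ is a sublimb of $B$, and $C'$ is any rooted tree with $f_{C'}\equiv f_C\pmod{I_A}$, then $C'\cong C$.

Comparing degrees gives $|C'|=|C|$.
We induct on this order, the case of order $1$ being clear.
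Let $C_1,\dots,C_r$ and $C'_1,\dots,C'_t$ be the branches of $C$ and $C'$.
By \eqref{eq:recursion},
\[
g_{C_1}\cdots g_{C_r}\equiv g_{C'_1}\cdots g_{C'_t}\pmod{I_A}.
\]
The ring $(\Lambda/I_A)[y]$ has unique factorization, all the factors are monic of positive degree, and those on the left are irreducible by Lemma~\ref{lem:eisenstein}(a).
Hence $\{1,\dots,r\}$ can be partitioned into nonempty sets $E_1,\dots,E_t$ with $g_{C'_j}\equiv\prod_{i\in E_j}g_{C_i}$.
Applying $\varphi$ and using \eqref{eq:phi}, we find
\[
\varphi\Big(\prod_{i\in E_j}g_{C_i}\Big)\equiv\varphi(g_{C'_j})=0\pmod{I_A}.
\]
By Lemma~\ref{lem:eisenstein}(b), each $E_j$ is a singleton.
So $t=r$ and, after renumbering, $g_{C'_i}\equiv g_{C_i}$ for all $i$.
Removing constant terms gives $f_{C'_i}\equiv f_{C_i}$.
By induction $C'_i\cong C_i$ for all $i$, and so $C'\cong C$.
\end{proof}

Theorems~\ref{thm:gap} and~\ref{thm:cancel} combine into a criterion that refers to $T$ alone.

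\begin{corollary}\label{cor:criterion}
If $T$ has a gap $(P,C,Q)$ such that some branch of $C$ is a nonresonant limb of $T$, then $T$ is determined by its CSF.
\end{corollary}

\section{The chromatic symmetric function determines almost every tree}\label{sec:random}

We now show that a random tree satisfies Corollary~\ref{cor:criterion}.
Throughout this section, $T$ is chosen uniformly either from the labeled trees on $n$ vertices or from the isomorphism classes of such trees.
We assume that $n$ is large, and all implied constants are absolute.

\subsection{Random rooted trees}

Give each isomorphism class $B$ of trees, or of rooted trees, the weight $\mu(B)=1/|\Aut(B)|$ in the labeled model and $\mu(B)=1$ in the unlabeled model.
In both models the class of $T$ is chosen with probability proportional to its weight.
Let $w_k$ be the total weight of the rooted trees of order $k$, and let $\rho$ be the radius of convergence of $\tau(x)=\sum_kw_kx^k$.
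Then $\tau=\zeta e^{\tau}$, where
\[
\zeta(x)=x\quad\text{(labeled)},\qquad\quad \zeta(x)=x\exp\Big(\sum_{i\geq2}\tau(x^i)/i\Big)\quad\text{(unlabeled)}.
\]
We use the classical facts
\begin{equation}\label{eq:otter}
0<\rho<1,\qquad\tau(\rho)=1,\qquad w_k\rho^k=\Theta(k^{-3/2}).
\end{equation}
In the labeled model they follow from Cayley's formula $w_k=k^{k-1}/k!$.
In the unlabeled model they are due to P\'olya and Otter; see \cite{Otter} or \cite[\S VII.5]{FS}.

By \eqref{eq:otter}, the formula $\Pr(\Gamma=C)=\mu(C)\rho^{|C|}$ defines a random rooted tree $\Gamma$, and $\Pr(|\Gamma|=k)=\Theta(k^{-3/2})$.
Let $\Gamma_1,\Gamma_2,\dots$ be independent copies of $\Gamma$.

Given rooted trees $C_1,\dots,C_r$, let $[C_1,\dots,C_r]$ be the tree obtained by joining consecutive roots by edges; this is Joyal's construction of a vertebrate \cite{Joyal}.
Each directed path in $T$ gives a \defterm{decomposition} $T=[C_1,\dots,C_r]$.
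Its \defterm{partial sums} are the numbers $\sigma_i=|C_1|+\dots+|C_i|$.
The first lemma lets us treat the terms of a decomposition as independent, at a polynomial cost.

\begin{lemma}\label{lem:transfer}
Let $\mathcal{E}$ be a set of $r$-tuples of isomorphism classes of rooted trees.
The probability that $T$ has a decomposition in $\mathcal{E}$ is at most $O(n^{5/2})\Pr\big((\Gamma_1,\dots,\Gamma_r)\in\mathcal{E}\big)$.
\end{lemma}

\begin{proof}
If $T=[C_1,\dots,C_r]$, then $\prod_i\Aut(C_i)$ embeds in $\Aut(T)$.
So in both models $\mu(T)\leq\prod_i\mu(C_i)=\rho^{-n}\prod_i\Pr(\Gamma=C_i)$.
Sum over the tuples in $\mathcal{E}$ of total order $n$.
Then divide by the total weight of the trees of order $n$, which is at least $w_n/n=\Omega(\rho^{-n}n^{-5/2})$.
\end{proof}

\begin{lemma}\label{lem:escape}
Let $z\geq1$, let $Z$ be a set of at most $z$ integers, and let $x\in\Zz$.
The probability that $x+|\Gamma_1|+\dots+|\Gamma_i|\in Z$ for all $i=1,\dots,h$ is at most $\exp(-\Omega(h/\sqrt z))$.
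\end{lemma}

\begin{proof}
From any position, at least $z$ of the step lengths $1,\dots,\lceil2z\rceil$ lead outside $Z$, and each has probability $\Omega(z^{-3/2})$.
So each step ends outside $Z$ with conditional probability $\Omega(z^{-1/2})$.
\end{proof}

The \defterm{height} of a rooted tree is the largest number of vertices on a path starting at the root.
Estimates of the next kind are well known (see \cite{FGOR}); we give a proof that covers both models.

\begin{lemma}\label{lem:height}
For $a\geq1$ and an integer $h\geq1$, the probability that $\Gamma$ has order at least $a$ and height at most $h$ is at most $2\exp(-\Omega(a/h^2))$.
\end{lemma}

\begin{proof}
Let $\tau_j$ be the part of $\tau$ contributed by the trees of height at most $j$.
Then $\tau_0=0$ and $\tau_{j+1}(x)\leq\zeta(x)e^{\tau_j(x)}$ for $0<x<\sqrt\rho$.
The function $\zeta$ is analytic on this interval, which contains $\rho$, and $\zeta(\rho)=1/e$.
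So there is an absolute constant $c>0$ such that $x=\rho e^{c/h^2}$ lies in the interval and satisfies $\zeta(x)\leq e^{\delta-1}$, where $\delta=1/(4h^2)$.

We claim that $\tau_j(x)\leq1+2j\delta$ for $j\leq h$.
If this holds for some $j<h$, then $u=(2j+1)\delta$ is at most $1/(2h)$, and
\[
\tau_{j+1}(x)\leq e^u\leq1+u+u^2\leq1+(2j+2)\delta.
\]
Thus $\tau_h(x)\leq2$, and the probability in question is at most $(\rho/x)^a\tau_h(x)\leq2e^{-ca/h^2}$.
\end{proof}

\subsection{The orders of limbs are sparse}

Set
\[
\eps=1/400,\qquad M=n^{5/6},\qquad W=\lceil n^{\eps}M\rceil,\qquad N=n^{1-5\eps}.
\]
Call an event \defterm{negligible} if its probability is at most $\exp(-\Omega(n^\eps))$.
A bound of this form absorbs the factor $O(n^{5/2})$ in Lemma~\ref{lem:transfer}.
It also absorbs a union bound over the length of a decomposition, or over any other parameter with at most $n$ values; we use this without comment.
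For $Y\subseteq\Zz$, let
\[
Y^+=\{x\in\Zz\colon[x,x+W)\cap Y\neq\emptyset\}.
\]
Note that \eqref{eq:otter} gives
\begin{equation}\label{eq:truncated}
\Ee\min(1,|\Gamma|/W)=O(W^{-1/2}).
\end{equation}

\begin{lemma}\label{lem:typical}
Outside a negligible event, $T$ has the following properties.
\begin{enumerate}[label=\textup{(T\arabic*)}]
\item Every limb of order at least $M$ has height at least $n^{5/12-\eps}$, and $T$ has height at least $n^{1/2-\eps}$ wherever it is rooted.
\item In every decomposition, $\sigma_i\geq i^2n^{-2\eps}$ for all $i$.
\item $|\Sigma(T)|\leq n^{3/4+2\eps}$ and $\big|(\Sigma(T)\cap[N,n/2])^+\big|\leq n^{11/12+8\eps}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Property (T1) follows from Lemmas~\ref{lem:transfer} and~\ref{lem:height}, applied to decompositions with two terms and with one term.

Property (T2) is trivial for $i\leq n^\eps$.
If it fails for a larger $i$, then $\sigma_1,\dots,\sigma_i$ all lie among the positive integers below $z=i^2n^{-2\eps}$.
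Since $i/\sqrt z=n^\eps$, this is negligible by Lemmas~\ref{lem:transfer} and~\ref{lem:escape}.

By (T2), every decomposition has $r\leq n^{1/2+\eps}$ terms.
The variables $\xi_i=\min(1,|\Gamma_i|/W)$ satisfy $\Ee e^{\xi_i}\leq1+2\,\Ee\xi_i$.
For such $r$, Markov's inequality and \eqref{eq:truncated} give
\[
\Pr\big(\xi_1+\dots+\xi_r\geq n^{1/12+\eps}\big)\leq\exp\big(O(rW^{-1/2})-n^{1/12+\eps}\big),
\]
which is negligible because $rW^{-1/2}\leq n^{1/12+\eps/2}$.
By Lemma~\ref{lem:transfer}, we may therefore assume that every decomposition of $T$ satisfies
\begin{equation}\label{eq:onepath}
\big|\{\sigma_1,\dots,\sigma_r\}^+\big|\leq W+\sum_{i=1}^r\min(W,|C_i|)=O(n^{11/12+2\eps}).
\end{equation}

Now root $T$ at a centroid, so that every element of $\Sigma(T)\cap[1,n/2]$ is the order of a sublimb.
For $k\geq1$, the minimal sublimbs among those of order at least $k$ are pairwise disjoint, so there are at most $n/k$ of them.
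Each gives a decomposition, along the path from its root to the centroid.
Every sublimb of order at least $k$ contains a minimal one.
Hence every element of $\Sigma(T)\cap[k,n/2]$ is a partial sum of one of these decompositions.

Taking $k=n^{3/4}$, and using the symmetry of $\Sigma(T)$ about $n/2$, we get $|\Sigma(T)|\leq2(n^{3/4}+n^{3/4+\eps})$.
Taking $k=N$ and using \eqref{eq:onepath}, we get $|(\Sigma(T)\cap[N,n/2])^+|=O(n^{11/12+7\eps})$.
This proves (T3).
\end{proof}

\subsection{Nonresonant limbs and gaps}

\begin{proposition}\label{prop:nonresonant}
Outside a negligible event, every limb of $T$ of order at least $M$ is nonresonant.
\end{proposition}

\begin{proof}
For a rooted tree $B$ and $1\leq s\leq n$, let $Z(B,s)$ be the set of positive divisors of the positive integers of the form $k$ or $s-k$ with $k\in K(B)$.

Suppose that $T$ satisfies (T1) and (T3), and that a limb $A$ of order at least $M$ violates the definition of nonresonance for some $s$.
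Put $B=T-A$ and $h=\lfloor n^{5/12-\eps}\rfloor$.
By (T1), there is a path on $h$ vertices in $A$ that ends at the root.
It gives a decomposition $T=[C_1,\dots,C_h,B]$ in which $\sigma_1,\dots,\sigma_h$ are orders of sublimbs of $A$.
Moreover $K(B)\subseteq\Sigma(T)$, and a positive integer not exceeding $n$ has $n^{o(1)}$ divisors. Therefore
\[
\sigma_1,\dots,\sigma_h\in Z(B,s)\qquad\text{and}\qquad|Z(B,s)|\leq n^{3/4+3\eps}.
\]
If the $h+1$ terms are replaced by independent copies of $\Gamma$, we can condition on the last one and apply Lemma~\ref{lem:escape}.
The displayed event then has probability at most $\exp(-\Omega(n^{1/24-5\eps/2}))$.
Lemma~\ref{lem:transfer} completes the proof.
\end{proof}

Call a rooted tree \defterm{useful} if it has exactly one branch and the order of that branch lies in $[M,2M]$. Then
\begin{equation}\label{eq:useful}
\Pr(\Gamma\text{ is useful})=\sum_{M\leq a\leq2M}w_a\rho^{a+1}=\Omega(M^{-1/2}).
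\end{equation}

\begin{proposition}\label{prop:gap}
Outside a negligible event, $T$ has a gap $(P,C,Q)$ in which $C$ is useful.
\end{proposition}

\begin{proof}
We may assume (T1)--(T3). Let $h=\lfloor n^{1/2-7\eps}\rfloor$.

\claim{1}{There is a decomposition $T=[L,C_1,\dots,C_h,L']$ for which the numbers $x_i=|L|+|C_1|+\dots+|C_i|$ satisfy $N\leq x_0<x_h<n/2$ and $x_h-x_0<N$.}

By (T1), there is a decomposition with $r\geq n^{1/2-\eps}$ terms along a path ending at a centroid.
It has $\sigma_{r-2}<n/2$, and $\sigma_{\lceil r/2\rceil}\geq n^{1-4\eps}/4\geq N$ by (T2).
The terms with indices from $\lceil r/2\rceil+1$ to $r-2$ contain at least $n^{6\eps}/3$ disjoint runs of $h$ consecutive terms.
One of these runs has total order at most $3n^{1-6\eps}<N$.
Call it $C_1,\dots,C_h$, and merge the terms before it into $L$ and those after it into $L'$.
This proves Claim~1.
\medskip

Let $Y$ be the set of integers in $[N,n/2]$ of the form $k$ or $n-k$ with $k\in K(L)\cup K(L')$.
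It depends only on $L$, $L'$ and $n$, and it is contained in $\Sigma(T)$.
Call an index $i\in\{1,\dots,h\}$ \defterm{good} if $C_i$ is useful and $[x_{i-1},x_i]\cap Y=\emptyset$.
Call it \defterm{spoiled} if $|C_i|\geq M$ and $|C_i|\in K(D)$ for some other term $D$ of the decomposition.

\claim{2}{If $i$ is good and not spoiled, then $C_i$ is the middle part of a gap.}

Let $P$ and $Q$ be the limbs formed by the terms before and after $C_i$.
The edges joining the roots of the terms give limbs of orders $x_0<\dots<x_h$ and $n-x_0,\dots,n-x_h$, and the latter orders exceed $n/2$.
Every other edge lies in a term $D$ and gives limbs of orders $k$ and $n-k$, with $k\in K(D)$.
If $D$ is some $C_j$, then $k<N$ and $n-k>n/2$.
If $D$ is $L$ or $L'$, then those of $k$ and $n-k$ that lie in $[N,n/2]$ belong to $Y$.
So the only limbs with order in $[x_{i-1},x_i]$ are $P$ and $T-Q$, which is (G1).

Next, $|C_i|<N<n/2$, while all the numbers $x_j$, $n-x_j$ and $n-k$ above are at least $\min(|L|,|L'|)\geq N$.
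A limb of order $|C_i|$ would thus be a proper sublimb of a term, necessarily a term other than $C_i$.
Since $i$ is not spoiled, there is no such limb. This is (G2).

\claim{3}{Outside a negligible event, at least $n^{2\eps}$ indices are good.}

By (T3), $|Y^+|\leq z$, where $z=n^{11/12+8\eps}$.
By Lemma~\ref{lem:transfer}, it suffices to prove the claim when $L,L'$ are any fixed rooted trees satisfying this bound and $C_1,\dots,C_h$ are independent copies of $\Gamma$.

Cut the indices into consecutive blocks of length $2\lceil\sqrt z\rceil$, discarding any remainder.
Consider one block, and condition on the trees in the earlier blocks.
By Lemma~\ref{lem:escape}, with probability $\Omega(1)$ some index $i$ in the first half of the block has $x_i\notin Y^+$.
Take the first such $i$.
The next $\lceil\sqrt M\rceil$ trees lie in the same block and are independent of the past.
By \eqref{eq:useful}, one of them is useful with probability $\Omega(1)$.
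By \eqref{eq:truncated} and Markov's inequality, their total order is at least $W$ with probability $O(\sqrt{M/W})=o(1)$.
If their total order is less than $W$, then any useful tree among them has a good index, because $[x_i,x_i+W)$ misses $Y$.

So each block contains a good index with conditional probability $\Omega(1)$.
The number of blocks is $\Omega(h/\sqrt z)=\Omega(n^{1/24-11\eps})$, and $1/24-11\eps>5\eps$.
The claim follows by comparison with a binomial variable and Chernoff's bound.

\claim{4}{Outside a negligible event, at most $2n^{\eps}$ indices are spoiled.}

Let $K_i$ be the union of the sets $K(D)$ over the terms $D$ preceding $C_i$.
Since $K_i\subseteq\Sigma(T)$, an index spoiled by a preceding term satisfies
\begin{equation}\label{eq:spoiled}
|K_i|\leq n^{3/4+2\eps},\qquad|C_i|\geq M,\qquad|C_i|\in K_i.
\end{equation}
By Lemma~\ref{lem:transfer}, we may take the terms to be independent copies of $\Gamma$.
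Given the terms preceding $C_i$, the probability of \eqref{eq:spoiled} is
\[
O(n^{3/4+2\eps}M^{-3/2})=O(n^{-1/2+2\eps}),
\]
which is at most $1/(3h)$.
So the probability that at least $t$ indices satisfy \eqref{eq:spoiled} is at most $\binom ht(3h)^{-t}\leq3^{-t}$.
This is negligible for $t=\lceil n^\eps\rceil$.
Reversing the order of the terms gives the same bound for the indices spoiled by a later term, and proves Claim~4.
\medskip

Since $n^{2\eps}>2n^\eps$, some index is good and not spoiled, and Claim~2 applies.
\end{proof}

\begin{theorem}\label{thm:main}
For all sufficiently large $n$, the proportion of trees on $n$ vertices that are not determined by their chromatic symmetric function is at most $\exp(-n^{1/500})$.
This holds both for labeled and for unlabeled trees.
\end{theorem}

\begin{proof}
By Propositions~\ref{prop:nonresonant} and~\ref{prop:gap}, outside an event of probability $\exp(-\Omega(n^{1/400}))$, the tree $T$ has a gap $(P,C,Q)$ in which $C$ has a branch of order at least $M$, and this branch is nonresonant.
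Apply Corollary~\ref{cor:criterion}.
\end{proof}

\section{Further remarks}

\subsection{An invariant of all trees that the GDP misses}

The idea of sorting limbs by their orders modulo $m$ also gives information with no hypothesis on the tree.
Call a rooted tree \defterm{$m$-minimal} if $m$ divides its order but does not divide the order of any proper sublimb.

\begin{proposition}
For every tree $T$, every $m\geq1$ and every $k<n/2$, the CSF of $T$ determines the number of $m$-minimal limbs of order $k$.
The GDP does not determine these numbers.
\end{proposition}

\begin{proof}
Substitute $p_i=-1$ if $m\mid i$, and $p_i=0$ otherwise.
For a rooted tree $B$, this sends $\upol{B}$ to $0$ unless $m$ divides $|B|$.
In that case the surviving terms come from deleting an arbitrary subset of the edges that cut off a proper sublimb of order divisible by $m$, and deleting $j$ edges contributes $(-1)^{j+1}$.
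So $\upol{B}$ becomes $-1$ if $B$ is $m$-minimal, and $0$ otherwise.

Root $T$ at a centroid.
Its $m$-minimal proper sublimbs $B$ are pairwise disjoint, so $f_T$ becomes $y^n\prod_B(1-y^{-|B|})$.
For $i>n/2$, every subtree of order $i$ contains the centroid, so $[y^i]f_T=\partial_i\upol{T}$ by \eqref{eq:derivative}.
These coefficients determine, by induction on $k<n/2$, the number of factors with $|B|=k$.
Every limb of order less than $n/2$ is a proper sublimb, so the first assertion follows.

The trees $\Cat(2,2,1,3,3)$ and $\Cat(2,3,2,1,3)$ have the same GDP \cite[Figure~2]{APMWZ}.
The second has a $2$-minimal limb of order $4$, and the first has none.
\end{proof}

\subsection{Trees with small branches at the centroid}

When the common limb is a largest branch at the centroid, no divisibility condition is needed.

\begin{proposition}
If the largest branch at a centroid of $T$ is unique and has order at most $n/3$, then $T$ is determined by its CSF.
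\end{proposition}

\begin{proof}
Let $A$ be this branch, let $a=|A|$, and suppose that $\csf{T'}=\csf{T}$.
The tree $T$, and hence $T'$, has exactly one limb with order in $[a,n/2]$, and its order is $a$.
So $T'$ also has a unique largest branch $A'$ at a centroid, and $|A'|=a$.

Root $T$ at the centroid.
Every subtree of order greater than $a$ contains the root, and $A$ is the only subtree of order $a$ that avoids it.
For $0\leq j<a$ we have $n-a-j>a$, so \eqref{eq:derivative} gives
\[
[y^{n-j}]f_T=\partial_{n-j}\upol{T},\qquad[y^{n-a-j}]f_{T-A}=\partial_a\partial_{n-a-j}\upol{T}.
\]
As $f_T=g_Af_{T-A}$, these determine the top $a$ coefficients of $g_A$, and hence $f_A$.
The same computation applies to $T'$, so $A'\cong A$ by Lemma~\ref{lem:rooted}.
By Proposition~\ref{prop:congruence}, $f_{T-A}\equiv f_{T'-A'}\pmod{I_A}$.
Both sides have coefficients in $\Qq[p_1,\dots,p_a]$, so they are equal, and Lemma~\ref{lem:rooted} finishes the proof.
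\end{proof}

\subsection{The remaining trees}

Corollary~\ref{cor:criterion} does not apply to every tree; a path, for instance, has no gap.
Removing the nonresonance hypothesis from Theorem~\ref{thm:cancel} is equivalent to a positive answer to Stanley's question, since $A$ could then be a single vertex.
Example~\ref{ex:leaf} shows that the congruence of Proposition~\ref{prop:congruence} is not enough for that.
We have not tried to optimize the exponent $1/500$, but our probabilistic estimates cannot bring it to $1$.

\begin{question}
Is the proportion of trees on $n$ vertices that are not determined by their CSF at most $e^{-cn}$ for some $c>0$?
\end{question}

Our reconstruction uses the CSF in a nonlinear way, and it relies on coefficients that we do not know how to obtain from the GDP.

\begin{question}
Is almost every tree determined by its generalized degree polynomial?
\end{question}

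\end{document}
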